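\documentclass[preprint,12pt]{elsarticle}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newdefinition{definition}{Definition}[section]
\newproof{proof}{Proof}

\newcommand{\N}{\mathbb{N}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\tran}[1]{\xrightarrow{#1}}
\newcommand{\red}{\searrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\lev}{\mathit{lev}}
\newcommand{\cl}{\mathit{cl}}
\newcommand{\val}{\mathit{val}}
\newcommand{\Amb}{\mathcal{A}}
\newcommand{\Sol}{\mathcal{S}}
\newcommand{\Eq}{\mathrm{Eq}}

\begin{document}

\begin{frontmatter}

\title{BPA Bisimilarity is EXPTIME-complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that strong bisimilarity of basic process algebras (BPAs) is decidable in exponential time.
This improves the known doubly exponential upper bound and matches Kiefer's lower bound.
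Bisimilarity of probabilistic BPAs and regularity of BPAs are shown to be EXPTIME-complete as well.
\end{abstract}

\begin{keyword}
basic process algebra \sep bisimilarity \sep regularity \sep computational complexity
\end{keyword}

\end{frontmatter}

\section{Introduction} \label{sec-intro}

A basic task in verification is to decide whether two finitely described systems behave alike.
For nondeterministic systems the standard meaning of ``alike'' is \emph{bisimilarity}.
Its decidability and complexity have been studied for many classes of infinite-state systems; see~\cite{KuceraJ06,Roadmap} for surveys.

This paper concerns one of the simplest such classes, the \emph{basic process algebras (BPAs)}, or context-free processes.
A state of a BPA is a stack of symbols.
A rule $X \tran{a} \alpha$ allows the system to perform the action~$a$ and replace the topmost symbol~$X$ by the word~$\alpha$.
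The BPA is \emph{normed} if every stack can be emptied.

Baeten, Bergstra and Klop~\cite{BBK93} proved that bisimilarity of normed BPAs is decidable, and Hirshfeld, Jerrum and Moller~\cite{HJM96} gave a polynomial-time algorithm.
For arbitrary BPAs, decidability is due to Christensen, H\"uttel and Stirling~\cite{CHS95}.
Burkart, Caucal and Steffen~\cite{BCS95} found an elementary procedure and stated a doubly exponential bound, which Jan\v{c}ar~\cite{Jancar13} later proved explicitly.
On the side of lower bounds, Srba~\cite{Srba02} showed PSPACE-hardness and Kiefer~\cite{Kiefer13} showed EXPTIME-hardness, asking for the remaining gap to be closed.
Recently Po\c{c}as, Silva and Vasconcelos~\cite{PSV26} obtained an exponential-time algorithm for \emph{deterministic} BPAs; they record the general problem as open.
We prove that bisimilarity of arbitrary BPAs is in EXPTIME, and hence EXPTIME-complete.
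The algorithm runs in polynomial time when the number of stack symbols is fixed.

This places BPAs between their best-known relatives.
Bisimilarity is PSPACE-complete for one-counter processes~\cite{BGJ10} and for basic parallel processes~\cite{Jancar03}, and it is Ackermann-complete for pushdown automata~\cite{JS19,ZYLX20}.
Our method also closes two neighbouring gaps.
Bisimilarity of \emph{probabilistic} BPAs was known to be EXPTIME-hard~\cite{Kiefer13} and in 2EXPTIME~\cite{FJKW18}.
\emph{Regularity} of BPAs, which asks whether a process is bisimilar to some finite-state process, was known to be PSPACE-hard and in 2EXPTIME~\cite{BCS96,Srba02}; for pushdown systems see the recent work of G\"oller and Parys~\cite{GP26}.
We show that both problems are EXPTIME-complete.

As in~\cite{CHS95,BCS95,Jancar13}, we study the solutions $(u,v)$ of $Au \sim Bv$ for stack symbols $A,B$.
Some solutions arise from a decomposition of~$B$ into~$A$ and a remainder, and the others are exceptional.
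For deterministic BPAs the solutions obey uniqueness properties~\cite{PSV26}, but these fail under nondeterminism.
The earlier work shows that exceptional solutions are represented by words of exponential length, which leaves doubly exponentially many candidates.
Our proof has two parts:
\begin{itemize}
\item We show that exponentially many words suffice to represent the exceptional solutions, for all finite approximants of bisimilarity at once.
 The reason is that a suitable measure of the failure of left cancellation grows only \emph{additively} under concatenation.
\item We deduce that non-bisimilar symbols can be distinguished in exponentially many steps, and that the approximants up to this depth can be computed one after another.
\end{itemize}
The use of norm-reducing steps is classical~\cite{BBK93,HJM96}.
From~\cite{Jancar13} we take the use of ultimately periodic stacks and of equivalence levels; that paper also proves an exponential bound on the levels in the normed case.

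\section{Preliminaries} \label{sec-prel}

A \emph{BPA} consists of a finite set~$\Gamma$ of \emph{stack symbols}, a finite set~$\Sigma$ of \emph{actions}, and finitely many \emph{rules} $X \tran{a} \alpha$ with $X \in \Gamma$, $a \in \Sigma$ and $\alpha \in \Gamma^*$.
Its \emph{size} is $m := |\Gamma| + |\Sigma| + \sum (1+|\alpha|)$, where the sum is over all rules.
Throughout we put
\[
 n := |\Gamma| \qquad \text{and} \qquad M := m^n .
\]
The states are the finite and infinite words over~$\Gamma$, which form the set~$\Gamma^\infty$.
A rule $X \tran{a} \alpha$ induces the transitions $Xy \tran{a} \alpha y$ for all $y \in \Gamma^\infty$.
We omit the action when it does not matter.
Greek letters denote finite words, $\eps$ is the empty word, and $u,v,w,x,y,z$ range over~$\Gamma^\infty$.
A \emph{lasso} is a word $\gamma\delta^\omega$ with $\delta \ne \eps$.

For integers $k \le 0$, and for $k=-\infty$, let $\sim_k$ relate all states.
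For $k \ge 1$ let $x \sim_k y$ if every transition of either state is answered by a transition of the other, with the same action, so that the two targets are related by~$\sim_{k-1}$.
The~$\sim_k$ form a decreasing sequence of equivalences.
Since branching is finite, their intersection is \emph{(strong) bisimilarity}~$\sim$.
The \emph{level} of a pair is $\lev(x,y) := \sup\{k \mid x \sim_k y\} \in \N \cup \{\infty\}$.

A symbol without rules is \emph{dead}.
We assume that there are no dead symbols.
This can be arranged as in~\cite{Jancar13}: add a symbol~$\bot$, give $\bot$ and all dead symbols a self-loop with a fresh action, and replace each finite word~$\alpha$ under consideration by~$\alpha\bot$.
Levels are unchanged by this.
A finite word can in turn be represented by a fresh symbol whose only rule leads to it.
From now on, $x \sim_1 \eps$ holds only for $x=\eps$.

Let $A,B \in \Gamma$, and let $E$ be a set of pairs $(\sigma,\tau)$ with $A \to \sigma$ and $B \to \tau$.
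We say that $E$ \emph{matches} $(A,B)$ if for each rule of either symbol the other symbol has a rule with the same action, such that the two right-hand sides form a pair in~$E$.
For $k \ge 1$ we have
\begin{equation} \label{eq-step}
 Au \sim_k Bv \quad\Longleftrightarrow\quad \{(\sigma,\tau) \mid \sigma u \sim_{k-1} \tau v\} \text{ matches } (A,B).
\end{equation}
We need only four properties of matching.
It is preserved by enlarging~$E$; it can be tested in polynomial time; the identity matches $(A,A)$; and every successor of $A$ or~$B$ occurs, on its own side, in each matching set.

The \emph{norm} $\norm{\alpha} \in \N \cup \{\infty\}$ is the length of a shortest path from $\alpha$ to~$\eps$, and $\alpha$ is \emph{normed} if its norm is finite.
We have $\norm{\alpha\beta} = \norm{\alpha}+\norm{\beta}$ and $|\alpha| \le \norm{\alpha}$.
The following facts are standard, cf.~\cite{Jancar13}.

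\begin{lemma} \label{lem-basic}
For every integer~$k$:
\begin{itemize}
\item[(a)] If $x \sim_{k-\norm{\alpha}} y$, then $\alpha x \sim_k \alpha y$.
\item[(b)] If $\alpha \sim_k \beta$, then $\alpha x \sim_k \beta x$.
\item[(c)] If $\delta \ne \eps$, then $x \sim_k \delta x$ if and only if $x \sim_k \delta^\omega$.
\item[(d)] If $x \sim_k y \ne \eps$ and $x \to x'$, then $y \to y'$ for some $y'$ with $x' \sim_{k-1} y'$.
\end{itemize}
\end{lemma}
\begin{proof}
Parts (a) and~(b) follow from~\eqref{eq-step} by induction on~$k$; for~(a), note that a step lowers the norm by at most one.
For~(c) let $k \ge 1$.
If $x \sim_k \delta x$, then $x \sim_k \delta^k x \sim_k \delta^\omega$ by~(a).
If $x \sim_k \delta^\omega$, then $\delta x \sim_k \delta\delta^\omega = \delta^\omega$.
Part~(d) follows from~\eqref{eq-step} if $k \ge 1$, and from the absence of dead symbols otherwise.
\qed
\end{proof}
We use part~(a) without further mention.
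It implies that $\alpha x \sim \alpha$ for unnormed~$\alpha$, and that every word is $\sim_k$-equivalent to its first $k$ symbols.

A rule $X \to \alpha$ is \emph{reducing} if $\norm{\alpha} < \norm{X}$.
In that case $X$ is normed and $\norm{\alpha} = \norm{X}-1$.
Every normed symbol has a reducing rule.
We write $x \red y$ for a transition induced by a reducing rule.
List the normed symbols by nondecreasing norm.
A reducing rule of the $i$th symbol has only earlier symbols on its right-hand side.
By induction, both the norm of the $i$th symbol and the number of nonempty words that it reaches by reducing steps are at most $1+(m-1)m^{i-1} \le m^i \le M$.

A set of words is \emph{closed} if it is closed under reducing steps and under deleting the first symbol.
We write $\cl(Z)$ for the least closed superset of~$Z$.
Each nonempty word in $\cl(\{x\})$ has the form~$\rho y$, where $Yy$ is a suffix of~$x$ and $Y \red^* \rho \ne \eps$.
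So the closure of a finite word~$\gamma\delta$, or of a lasso $\gamma\delta^\omega$, has at most $M|\gamma\delta|+1$ elements.
We fix the sets
\begin{align*}
 R &:= \cl(\Gamma), \\
 P &:= \cl(\{\sigma\gamma \mid \gamma \in R, \text{ and $\sigma$ is a symbol or the right-hand side of a rule}\}), \\
 Q(A,B) &:= \{\gamma \mid B \red^{\norm{A}} \gamma\} \subseteq R .
\end{align*}
Then $P$ contains $R$, $\Gamma R$, and all successors of words in these two sets.
The cardinality of~$P$, the lengths of its words and their finite norms are all $M^{O(1)}$, and $P$ can be computed in time $M^{O(1)}$.
The set $Q(A,B)$ is empty unless $\norm{A} \le \norm{B} < \infty$.
Each $\gamma \in Q(A,B)$ satisfies $\norm{A\gamma} = \norm{B}$, and $Q(A,A) = \{\eps\}$ for normed~$A$.
All constants hidden in $O(\cdot)$ are absolute.

\section{Main Result} \label{sec-main}

In the \emph{BPA bisimilarity problem} we are given a BPA and symbols $X,X'$, and must decide whether $X \sim X'$.

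\begin{theorem} \label{thm-main}
The BPA bisimilarity problem is EXPTIME-complete.
For a BPA of size~$m$ with $n$ stack symbols it can be decided in time $m^{O(n^4)}$.
Moreover, $X \not\sim X'$ implies $\lev(X,X') \le m^{O(n^4)}$.
\end{theorem}

EXPTIME-hardness is Kiefer's theorem~\cite{Kiefer13}, so we have to prove the upper bounds.
In Section~\ref{sub-count} we count the exceptional solutions of $Au \sim_k Bv$.
In Section~\ref{sub-cover} we represent them by a small set of words, called a cover.
Section~\ref{sub-level} uses covers to bound the levels, and Section~\ref{sub-alg} uses them to compute the relations~$\sim_k$.

\subsection{Counting the Exceptional Solutions} \label{sub-count}

A \emph{ball} is a set $[x]_k := \{y \in \Gamma^\infty \mid y \sim_k x\}$, where $k$ is an integer.
Any two balls are nested or disjoint.
The \emph{width} of a family of balls is the supremum of the numbers of pairwise disjoint members.
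The width of a union of families is at most the sum of their widths.

\begin{definition}
A \emph{crossing} is a tuple $c = (\alpha,\alpha',\beta,\beta') \in P^4$ with $\norm{\alpha} < \norm{\alpha'}$ and $\norm{\beta} < \norm{\beta'}$.
A \emph{$k$-solution} of~$c$ is a pair $(u,v)$ with
\[
 \alpha u \sim_k \beta' v \qquad \text{and} \qquad \beta v \sim_k \alpha' u .
\]
We write $\Sol(c)$ for the family of all balls $[u]_{k-\norm{\alpha}}$, where $k$ is an integer and $(u,v)$ is a $k$-solution of~$c$.
\end{definition}

Note that $\alpha$ and $\beta$ are normed, and that a $k$-solution is a $j$-solution for all $j \le k$.
The definition is symmetric: $(v,u)$ is a $k$-solution of the \emph{mirrored} crossing $(\beta,\beta',\alpha,\alpha')$.
Crossings arise when two equivalent words cannot be reduced together.

\begin{lemma} \label{lem-descent}
Let $A$ be normed, $\norm{A} \le \norm{B}$, and $Au \sim_k Bv$.
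Then one of the following holds.
\begin{itemize}
\item[(i)] $u \sim_{k-\norm{A}} \gamma v$ for some $\gamma \in Q(A,B)$.
\item[(ii)] There is a crossing $(\alpha,\alpha',\beta,\beta')$ with $\norm{\alpha} < \norm{A}$ and $\norm{\beta} < \norm{B}$ that has a $j$-solution $(u,\hat v)$, where $j<k$ and $j - \norm{\alpha} = k - \norm{A}$.
 If $B$ is normed, then also $\hat v = v$ and $j - \norm{\beta} = k - \norm{B}$.
\end{itemize}
\end{lemma}
\begin{proof}
Take the largest $i \le \norm{A}$ for which there are $\sigma,\tau$ with $A \red^i \sigma$ and $B \red^i \tau$ and $\sigma u \sim_{k-i} \tau v$.
If $i = \norm{A}$, then (i) holds.
Otherwise $\sigma$ and~$\tau$ are nonempty.
Put $j := k-i-1$ and choose a step $\sigma \red \alpha$.
By Lemma~\ref{lem-basic}(d) there is a step $\tau \to \beta'$ with $\alpha u \sim_j \beta' v$.
This step is not reducing, by the choice of~$i$, so $\norm{\beta'} \ge \norm{\tau}$.

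If $B$ is normed, choose also a step $\tau \red \beta$.
In the same way we get $\sigma \to \alpha'$ with $\beta v \sim_j \alpha' u$ and $\norm{\alpha'} \ge \norm{\sigma}$.
Then $(u,v)$ is a $j$-solution of the crossing $(\alpha,\alpha',\beta,\beta')$.
If $B$ is unnormed, then so is~$\beta'$, and $\beta' v \sim \beta' u$.
Then $(u,u)$ is a $j$-solution of the crossing $(\alpha,\beta',\alpha,\beta')$.
\qed
\end{proof}

Next we measure the failure of left cancellation.
For normed~$\alpha$, let $\Amb(\alpha)$ consist of the ball~$\Gamma^\infty$ and of all balls $[x]_k$ for which there is $y \not\sim_k x$ with $\alpha x \sim_{k+\norm{\alpha}} \alpha y$.
Let $g(\alpha)$ be the width of~$\Amb(\alpha)$.
Thus $g(\eps)=1$, and
\begin{equation} \label{eq-cancel}
 \text{if } [x]_k \notin \Amb(\alpha) \text{ and } \alpha x \sim_{k+\norm{\alpha}} \alpha y, \text{ then } x \sim_k y .
\end{equation}

\begin{lemma} \label{lem-add}
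For normed $\alpha,\beta$ we have $g(\alpha\beta) \le g(\alpha) + g(\beta)$.
\end{lemma}
\begin{proof}
Take pairwise disjoint balls in $\Amb(\alpha\beta)$.
At most $g(\beta)$ of them belong to~$\Amb(\beta)$.
Write the others as $[x_i]_{k_i}$, with words $y_i \not\sim_{k_i} x_i$ such that $\alpha\beta x_i \sim_{k_i + \norm{\alpha\beta}} \alpha\beta y_i$.
By~\eqref{eq-cancel} we have $\beta x_i \not\sim_{k_i+\norm{\beta}} \beta y_i$, so the balls $[\beta x_i]_{k_i+\norm{\beta}}$ belong to~$\Amb(\alpha)$.
They are pairwise disjoint: if $i \ne j$ and $k_i \le k_j$, then $x_i \not\sim_{k_i} x_j$, and \eqref{eq-cancel} gives $\beta x_i \not\sim_{k_i+\norm{\beta}} \beta x_j$.
Hence there are at most $g(\alpha)$ of them.
\qed
\end{proof}

The next lemma is the central step.
It matters that the bound is linear in~$g$: the product $g(\alpha)g(\beta)$ would lead to a doubly exponential estimate.

\begin{lemma} \label{lem-crossing}
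For every crossing $c = (\alpha,\alpha',\beta,\beta')$, the width of $\Sol(c)$ is at most $2(g(\alpha)+g(\beta))$.
\end{lemma}
\begin{proof}
Put $p := \norm{\alpha}$ and $q := \norm{\beta}$.
With a $k$-solution $(u,v)$ we associate the balls
\[
 D_i := \begin{cases} [u]_{i-p} & \text{if $k-i$ is even,} \\ [v]_{i-q} & \text{if $k-i$ is odd,} \end{cases}
 \qquad \text{for all integers } i \le k .
\]
Let $j \le k$ be the largest index such that either $k-j$ is even and $D_j \in \Amb(\alpha)$, or $k-j$ is odd and $D_j \in \Amb(\beta)$.
It exists because $D_i = \Gamma^\infty$ for $i \le 0$.
We call $D_j$ the \emph{anchor} of the solution.

Consider more than $2(g(\alpha)+g(\beta))$ solutions, each with its own~$k$.
We have to show that two of their balls~$D_k$ intersect.
Sort the solutions into four groups by the parities of $k$ and $k-j$.
Two groups have their anchors in~$\Amb(\alpha)$ and two in~$\Amb(\beta)$.
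So some group contains two solutions whose anchors intersect.
Denote their data by $u,v,k,j,D_i$ and $\tilde u,\tilde v,\tilde k,\tilde\jmath,\tilde D_i$, where $j \le \tilde\jmath$.

We claim that $D_i = \tilde D_i$ whenever $j \le i \le \min(k,\tilde k)$.
As $j$ and $\tilde\jmath$ have the same parity, $\tilde D_{\tilde\jmath} \subseteq \tilde D_j$.
So $D_j$ and $\tilde D_j$ are intersecting classes of the same equivalence, and the claim holds for $i=j$.
Now let $i>j$ and $D_{i-1} = \tilde D_{i-1}$.
Suppose that $k-i$ is even.
Then $v \sim_{i-1-q} \tilde v$, and since $\norm{\beta'} \ge q+1$ we get
\[
 \alpha u \ \sim_i\ \beta' v \ \sim_i\ \beta' \tilde v \ \sim_i\ \alpha \tilde u .
\]
By the choice of~$j$ we have $D_i \notin \Amb(\alpha)$, so \eqref{eq-cancel} yields $u \sim_{i-p} \tilde u$, that is, $D_i = \tilde D_i$.
If $k-i$ is odd, the same argument applies to the second equation of the crossing.
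This proves the claim.

For $i = \min(k,\tilde k)$ the number $k-i$ is even, so the claim gives $u \sim_{i-p} \tilde u$.
Hence $[u]_{k-p}$ and $[\tilde u]_{\tilde k-p}$ intersect.
\qed
\end{proof}

\begin{proposition} \label{prop-width}
There is $G \le M^{O(n)}$ such that $\Sol(c)$ has width at most~$G$ for every crossing~$c$.
\end{proposition}
\begin{proof}
Let $X_1,X_2,\ldots$ be the normed symbols, ordered by nondecreasing norm, and put $g_i := \max\{1,g(X_1),\ldots,g(X_i)\}$.
Let $A = X_{i+1}$, and suppose that $x \not\sim_k y$ and $Ax \sim_{k+\norm{A}} Ay$.
Apply Lemma~\ref{lem-descent} with $B = A$.
Case~(i) would give $x \sim_k y$.
So $[x]_k \in \Sol(c)$ for a crossing $c=(\alpha,\alpha',\beta,\beta')$ with $\norm{\alpha},\norm{\beta} < \norm{A}$.
Each of $\alpha$ and~$\beta$ consists of at most $M$ symbols from $X_1,\ldots,X_i$.
By Lemmas \ref{lem-add} and~\ref{lem-crossing}, the width of~$\Sol(c)$ is at most $4Mg_i$.
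As there are at most $|P|^4$ crossings,
\[
 g_{i+1} \ \le\ 1 + 4M|P|^4 g_i \ \le\ 5M|P|^4 g_i .
\]
Therefore $g(X) \le M^{O(n)}$ for all normed~$X$.
The words in~$P$ have length $M^{O(1)}$, so another application of the two lemmas completes the proof.
\qed
\end{proof}

\subsection{Covers} \label{sub-cover}

\begin{definition}
A \emph{$k$-cover} is a finite closed set~$W$ of finite words and lassos such that
\begin{itemize}
\item $W$ contains $\eps$ and all words $\delta^\omega$ with $\eps \ne \delta \in P$, and
\item for every crossing $(\alpha,\alpha',\beta,\beta')$, every $j<k$ and every $j$-solution $(u,v)$ there is $w \in W$ with $u \sim_{j-\norm{\alpha}} w$.
\end{itemize}
A \emph{full cover} is a set that is a $k$-cover for all~$k$.
\end{definition}

By mirroring, a $k$-cover also contains a word~$w'$ with $v \sim_{j-\norm{\beta}} w'$.
A $k$-cover is an $i$-cover for all $i \le k$.
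The closure~$W_1$ of the words listed in the first condition is a $1$-cover, and $|W_1| \le M^{O(1)}$.

\begin{proposition} \label{prop-cover}
There is a full cover with at most $M^{O(n)}$ elements.
\end{proposition}
\begin{proof}
We first approximate solutions by short lassos.
Let $(u,v)$ be a $k$-solution of $(\alpha,\alpha',\beta,\beta')$, and put $p := \norm{\alpha}$ and $q := \norm{\beta}$.
We treat both $u$ and~$v$, so by mirroring we may assume $p \le q$.
Apply Lemma~\ref{lem-basic}(d) to $\alpha u \sim_k \beta' v$ along a path $\alpha \red^p \eps$.
As $\norm{\beta'} > q \ge p$, we obtain a word~$\gamma$ with
\[
 \beta' \to^p \gamma, \qquad \norm{\gamma} > q-p, \qquad u \sim_{k-p} \gamma v .
\]
Then $\beta v \sim_k \alpha' u \sim_k \alpha'\gamma v$ and $\norm{\alpha'\gamma} > q$.
Following a path $\beta \red^q \eps$ in the same way, we obtain $\delta \ne \eps$ with $\alpha'\gamma \to^q \delta$ and $v \sim_{k-q} \delta v$.
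By Lemma~\ref{lem-basic}(c),
\[
 v \sim_{k-q} \delta^\omega \qquad \text{and hence} \qquad u \sim_{k-p} \gamma\delta^\omega .
\]
A step adds at most $m$ symbols, so $|\gamma\delta| \le M^{O(1)}$.
Let $L$ be the finite set of all lassos within this length bound.
We have shown that every ball of every family~$\Sol(c)$ meets~$L$.

Fix~$c$ and consider the sets $D \cap L$ with $D \in \Sol(c)$.
The inclusion-minimal ones come from pairwise disjoint balls, so there are at most $G$ of them.
Pick one lasso from each.
Every ball of $\Sol(c)$ contains a picked lasso.
The closure of $W_1$ and of the lassos picked for all crossings is a full cover of size $M^{O(n)}$.
\qed
\end{proof}

The following three lemmas contain all that we need about covers.

\begin{lemma}[decomposition] \label{lem-dec}
Let $W$ be a $k$-cover and $\norm{A} \le \norm{B}$.
Then $Au \sim_k Bv$ if and only if one of the following holds.
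\begin{itemize}
\item[(D1)] For some $\gamma \in Q(A,B)$ we have $u \sim_{k-\norm{A}} \gamma v$ and $A\gamma v \sim_k Bv$.
\item[(D2)] For some $w,w' \in W$ we have $u \sim_{k-\norm{A}} w$ and $v \sim_{k-\norm{B}} w'$ and $Aw \sim_k Bw'$.
\end{itemize}
\end{lemma}
\begin{proof}
Clearly each condition implies $Au \sim_k Bv$.
For the converse, if $A$ is unnormed, then (D2) holds with $w=w'=\eps$.
Otherwise apply Lemma~\ref{lem-descent}.
In case~(i) we have $A\gamma v \sim_k Au \sim_k Bv$, which gives~(D1).
In case~(ii) the cover provides~$w$, and it provides~$w'$ if $B$ is normed; for unnormed~$B$ take $w'=\eps$.
Then $Aw \sim_k Au \sim_k Bv \sim_k Bw'$, which gives~(D2).
\qed
\end{proof}

\begin{lemma}[division] \label{lem-div}
Let $W$ be a $k$-cover and let $Z \supseteq W$ be closed.
If $\alpha x \sim_k z$ with $z \in Z$, then $x \sim_{k-\norm{\alpha}} z'$ for some $z' \in Z$.
\end{lemma}
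\begin{proof}
We use induction on~$k$.
The claim is trivial if $\alpha = \eps$ or $k \le \norm{\alpha}$.
Otherwise $\alpha = A\alpha_1$ is normed, and $z = Bz_1$ with $z_1 \in Z$.
Apply Lemma~\ref{lem-dec}, exchanging the two sides if $\norm{B} < \norm{A}$.
One of the following results:
\begin{itemize}
\item $\alpha_1 x \sim_{k-\norm{A}} w$ with $w \in W$;
\item $\alpha_1 x \sim_{k-\norm{A}} \gamma z_1$ with $\gamma \in Q(A,B)$, where $\gamma z_1 \in Z$ as $Z$ is closed;
\item $\gamma\alpha_1 x \sim_{k-\norm{B}} z_1$ with $\gamma \in Q(B,A)$.
\end{itemize}
In each case $k$ and the norm of the word in front of~$x$ have dropped by the same positive amount, and the induction hypothesis applies.
\qed
\end{proof}

The third lemma says that an equation $\alpha x \sim_k \beta x$ depends on~$x$ only through its levels with the words of the cover.
Given $W$ and $s \in \N$, write $x \preceq_j y$ if
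\[
 x \sim_i w \ \text{ implies } \ y \sim_{i-s} w \qquad \text{for all $w \in W$ and $i \le j$.}
\]
This is trivially true for $j \le 0$, including $j=-\infty$.

\begin{lemma}[replacement] \label{lem-repl}
Let $W$ be a $k$-cover, $s \in \N$ and $\alpha,\beta \in P$.
Suppose that $x \preceq_{k - \min(\norm{\alpha},\norm{\beta})} y$.
Then $\alpha x \sim_k \beta x$ implies $\alpha y \sim_{k-s} \beta y$.
\end{lemma}
\begin{proof}
We first observe that for all words $\eta, x, y$ and all $j \le k$,
\begin{equation} \label{eq-push}
 x \preceq_{j-\norm{\eta}} y \quad \text{implies} \quad \eta x \preceq_j \eta y .
\end{equation}
This is clear for unnormed~$\eta$.
Otherwise let $\eta x \sim_i w$ with $i \le j$ and $w \in W$.
Lemma~\ref{lem-div} gives $w' \in W$ with $x \sim_{i-\norm{\eta}} w'$.
Then $y \sim_{i-s-\norm{\eta}} w' \sim_{i-s-\norm{\eta}} x$, and so $\eta y \sim_{i-s} \eta x \sim_i w$.

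We prove the lemma by induction on~$k$, for all $\alpha,\beta,x,y$.
It is trivial if $k \le s$ or $\alpha=\beta=\eps$.
If exactly one of the two words is empty, say $\alpha$, then $x \sim_k \beta^\omega \in W$ by Lemma~\ref{lem-basic}(c).
Hence $y \sim_{k-s} \beta^\omega$, and thus $y \sim_{k-s} \beta y$.

In the remaining case write $\alpha = A\alpha_1$ and $\beta = B\beta_1$, where by symmetry $\norm{A} \le \norm{B}$.
By~\eqref{eq-push},
\[
 \alpha_1 x \preceq_{k-\norm{A}} \alpha_1 y \qquad \text{and} \qquad \beta_1 x \preceq_{k-\norm{B}} \beta_1 y .
\]
Apply Lemma~\ref{lem-dec} to $A(\alpha_1 x) \sim_k B(\beta_1 x)$.
If (D2) holds with $w,w'$, these two relations give $\alpha y \sim_{k-s} Aw \sim_k Bw' \sim_{k-s} \beta y$.

Suppose that (D1) holds with~$\gamma$, and put $v := \beta_1 x$ and $v' := \beta_1 y$.
The words $\alpha_1$ and $\gamma\beta_1$ lie in~$P$ and have norms $\norm{\alpha}-\norm{A}$ and $\norm{\beta}-\norm{A}$.
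So the induction hypothesis turns $\alpha_1 x \sim_{k-\norm{A}} \gamma\beta_1 x$ into $\alpha_1 y \sim_{k-s-\norm{A}} \gamma v'$.
Hence $\alpha y \sim_{k-s} A\gamma v'$.
For all rules $A \to \sigma$ and $B \to \tau$, the words $\sigma\gamma$ and~$\tau$ lie in~$P$ and have norm at least $\norm{B}-1$.
Since $v \preceq_{k-\norm{B}} v'$, the induction hypothesis shows that
\[
 \sigma\gamma v \sim_{k-1} \tau v \quad \text{implies} \quad \sigma\gamma v' \sim_{k-s-1} \tau v' .
\]
By~\eqref{eq-step} and $A\gamma v \sim_k Bv$ we conclude that $A\gamma v' \sim_{k-s} Bv' = \beta y$.
\qed
\end{proof}

\subsection{An Exponential Bound on the Levels} \label{sub-level}

Fix a full cover~$W$ as in Proposition~\ref{prop-cover}, and let
\[
 V := PW = \{\pi w \mid \pi \in P,\ w \in W\} .
\]
This set is closed, contains $P$ and~$W$, and has $M^{O(n)}$ elements.
Whenever $Q(A,B)$ is nonempty, put $\ell(A,B) := \max\{\lev(A\gamma,B) \mid \gamma \in Q(A,B)\}$.
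For $k \in \N$ let
\[
 \lambda(k) := \max\big(\{M\} \cup \{\ell(A,B) \mid \ell(A,B) < k\}\big) .
\]

\begin{lemma} \label{lem-gap}
Let $k \ge 1$.
If $\sim_{k-\lambda(k)}$ and $\sim_k$ agree on~$V$, then $\sim_k$ and $\sim_{k+1}$ agree on~$V$.
\end{lemma}
\begin{proof}
We begin with three consequences of the hypothesis.
\begin{itemize}
\item[(1)] The relations $\sim_k$ and $\sim_{k+1}$ agree on $\Gamma R W$.
 Indeed, all successors of these words lie in~$V$, where $\sim_{k-1}$ and $\sim_k$ agree.
\item[(2)] If $u,u' \in V$ and $u \sim_{k-\norm{A}} u'$, then $Au \sim_{k+1} Au'$.
 This is clear for unnormed~$A$, and otherwise $\norm{A} \le \lambda(k)$ gives $u \sim_k u'$.
\item[(3)] If $u,v \in V$, and (D2) holds for $Au$ and~$Bv$ at level~$k$, then $Au \sim_{k+1} Bv$.
 Indeed, $Au \sim_{k+1} Aw \sim_{k+1} Bw' \sim_{k+1} Bv$ by (1) and~(2).
\end{itemize}
Now take two $\sim_k$-equivalent words of~$V$.
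We may assume that they are nonempty, say $Au$ and $Bv$ with $\norm{A} \le \norm{B}$.
Then $u,v \in V$, and $\gamma v \in V$ for all $\gamma \in Q(A,B)$.
By Lemma~\ref{lem-dec} and~(3) we may assume that (D1) holds with some~$\gamma$.
Put $\ell := \ell(A,B)$.

Suppose that $\ell < k$.
We claim that $v \sim_{k-\ell} w$ for some $w \in W$.
If not, then for $s := k-\ell-1$ we have $v \preceq_j \eps$ for all~$j$.
Lemma~\ref{lem-repl} then turns $A\gamma v \sim_k Bv$ into $A\gamma \sim_{\ell+1} B$, contrary to the definition of~$\ell$.
This proves the claim.
As $\ell \le \lambda(k)$, it follows that $v \sim_k w$.
So $A\gamma w \sim_k Bw$, and with (1) and~(2) we get
\[
 Au \ \sim_{k+1}\ A\gamma v \ \sim_{k+1}\ A\gamma w \ \sim_{k+1}\ Bw \ \sim_{k+1}\ Bv .
\]

Suppose that $\ell \ge k$.
Choose $\gamma_0 \in Q(A,B)$ with $A\gamma_0 \sim_k B$.
By~(1) and Lemma~\ref{lem-basic}(b) we have $A\gamma_0 v \sim_{k+1} Bv$.
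In particular $Au \sim_k A\gamma_0 v$.
By Lemma~\ref{lem-dec}, this pair satisfies either $u \sim_{k-\norm{A}} \gamma_0 v$ or~(D2).
So (2) or~(3) gives $Au \sim_{k+1} A\gamma_0 v \sim_{k+1} Bv$.
\qed
\end{proof}

\begin{proposition} \label{prop-level}
If $X,X' \in \Gamma$ and $X \not\sim X'$, then $\lev(X,X') \le M^{O(n^3)}$.
\end{proposition}
\begin{proof}
Let $\Lambda$ be the set of finite levels of pairs from~$V$.
It contains $\lev(X,X')$ and all finite numbers $\ell(A,B)$.
Each element of~$\Lambda$ marks a proper refinement of a partition of~$V$, so $|\Lambda| \le |V|$.
By Lemma~\ref{lem-gap}, for each positive $k \in \Lambda$ there is $k' \in \Lambda$ with $k-\lambda(k) \le k' < k$.
As $\lambda$ is nondecreasing, iterating this gives
\[
 k \le |V| \cdot \lambda(k) \qquad \text{for all } k \in \Lambda .
\]
Let $t(k) \le n^2$ be the number of pairs $(A,B)$ with $\ell(A,B) < k$.
The number $\lambda(k)$ either equals~$M$ or is an element of~$\Lambda$ with $t(\lambda(k)) < t(k)$.
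By induction on~$t(k)$ we obtain $k \le M|V|^{t(k)+1} \le M^{O(n^3)}$.
\qed
\end{proof}

\subsection{The Algorithm} \label{sub-alg}

The proof of Proposition~\ref{prop-cover} does not yield an efficient construction.
We therefore build covers level by level: a $k$-cover lets us decide~$\sim_k$, and this lets us compute a $(k+1)$-cover.
Questions about $\sim_k$ involve only the first $k$ symbols of each word, so these are all that the following procedure reads.

\begin{lemma} \label{lem-decide}
Given a $k$-cover~$W$, words $x,y$ and $j \le k$, one can decide $x \sim_j y$ in time polynomial in $M$, $k$ and~$|W|$.
\end{lemma}
\begin{proof}
The \emph{$j$-profile} of a word~$x$ is the set of all $(w,i) \in W \times \{1,\ldots,j\}$ with $x \sim_i w$.
If $(w,i)$ is an element with maximal~$i$, then the profile equals the $i$-profile of~$w$.
So there are at most $1+j|W|$ different $j$-profiles.
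By Lemma~\ref{lem-repl} with $s=0$,
\begin{equation} \label{eq-key}
 \parbox{0.82\textwidth}{for $\gamma \in Q(A,B)$, the truth of $A\gamma v \sim_j Bv$ depends on~$v$ only through its $j$-profile.}
\end{equation}

The \emph{$j$-table} records whether $Aw \sim_i Bw'$, for all $A,B \in \Gamma$, $w,w' \in W$ and $1 \le i \le j$.
Note that every nonempty word of~$W$ has the form~$Bw'$ with $w' \in W$.
By Lemma~\ref{lem-div}, for $w \in W$ and $i \le j$,
\[
 Ax \sim_i w \quad\Longleftrightarrow\quad x \sim_{i-\norm{A}} w' \text{ and } Aw' \sim_i w \text{ for some } w' \in W .
\]
Given the $j$-table, we can thus compute the $j$-profile of a finite word in polynomial time, reading it from right to left.
Hence we can also test (D2) at level~$j$.

The following procedure $\Eq(j,x,y)$ decides $x \sim_j y$, provided that the $j$-table is known.
It maintains a cache that is shared by all calls.
\begin{enumerate}
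\item If $j \le 0$, return true.
 Cut $x$ and $y$ to their first $j$ symbols.
 If one of them is empty, return whether both are.
 Otherwise write $x = Au$ and $y = Bv$, exchanging them if necessary so that $\norm{A} \le \norm{B}$.
\item If (D2) holds for $Au$ and $Bv$ at level~$j$, return true.
\item For each $\gamma \in Q(A,B)$, determine whether $A\gamma v \sim_j Bv$, as follows.
 Look up the key consisting of $j,A,B,\gamma$ and the $j$-profile of~$v$.
 If it is not in the cache, compute the answer from~\eqref{eq-step} by at most $m^2$ calls $\Eq(j-1,\cdot,\cdot)$, and store it.
 If no $\gamma$ passes this test, return false.
 Otherwise fix any one~$\gamma$ that does.
\item If (D2) holds for $Au$ and $A\gamma v$ at level~$j$, return true.
 Otherwise return $\Eq(j-\norm{A},u,\gamma v)$.
\end{enumerate}
Steps 2 and~3 are correct by Lemma~\ref{lem-dec} and~\eqref{eq-key}.
In Step~4 we know that $A\gamma v \sim_j Bv$, so it remains to decide $Au \sim_j A\gamma v$.
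This is done correctly by Lemma~\ref{lem-dec}, as $Q(A,A) = \{\eps\}$.

We compute the $i$-table for $i = 1,\ldots,j$ in turn, using \eqref{eq-step} and calls $\Eq(i-1,\cdot,\cdot)$, and finally call $\Eq(j,x,y)$.
These are polynomially many initial calls.
There are at most $kn^2|R|(1+k|W|)$ keys.
Each is evaluated at most once, because all calls made during its evaluation have a smaller first argument.
So Step~3 issues polynomially many calls in total.
Every other call comes from Step~4, and a chain of such calls has length at most~$k$.
Hence there are polynomially many calls, each of which does a polynomial amount of work of its own.
\qed
\end{proof}

\begin{lemma} \label{lem-extend}
Let $k \ge 1$.
Given a $k$-cover~$W$, one can extend it to a $(k+1)$-cover by adding at most $|P|^4 G (kM+1)$ words of length at most $k+M$.
This takes time polynomial in $M$, $k$ and~$|W|$.
\end{lemma}
\begin{proof}
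Let $(u,v)$ be a $k$-solution of a crossing $(\alpha,\alpha',\beta,\beta')$.
It is also a $(k-1)$-solution, so $v \sim_{k-1-\norm{\beta}} w$ for some $w \in W$.
Since $\norm{\beta'} > \norm{\beta}$, we get
\[
 \alpha u \ \sim_k\ \beta' v \ \sim_k\ \beta' w \ \in\ PW .
\]
The set $PW$ is closed and contains~$W$.
By Lemma~\ref{lem-div} there is $u' \in PW$ with $u \sim_{k-\norm{\alpha}} u'$.
Symmetrically, there is $v' \in PW$ with $v \sim_{k-\norm{\beta}} v'$.
Then $(u',v')$ is a $k$-solution too.

So for each crossing we use Lemma~\ref{lem-decide} to find all $k$-solutions in $PW \times PW$, and we keep one first component from each $\sim_{k-\norm{\alpha}}$-class.
By Proposition~\ref{prop-width} at most $G$ words are kept.
We cut each of them to its first $k$ symbols and add its closure to~$W$.
\qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm-main}]
By Proposition~\ref{prop-level} there is an absolute constant $C \in \N$ such that, for $K := m^{Cn^4}$, we have $X \sim X'$ if and only if $X \sim_K X'$.
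Starting from~$W_1$, apply Lemma~\ref{lem-extend} for $k = 1,\ldots,K-1$.
All covers obtained in this way have at most $|W_1| + K|P|^4G(KM+1)$ elements.
Then decide $X \sim_K X'$ by Lemma~\ref{lem-decide}.
The total time is polynomial in $M$, $G$ and~$K$, hence $m^{O(n^4)}$.
\qed
\end{proof}

\section{Remarks}

\subsection{Regularity}

A finite word is \emph{regular} if the words reachable from it fall into finitely many bisimilarity classes.
The \emph{BPA regularity problem} asks whether a given stack symbol is regular.

\begin{theorem} \label{thm-reg}
The BPA regularity problem is EXPTIME-complete.
A regular symbol reaches at most $m^{O(n^2)}$ bisimilarity classes.
\end{theorem}
\begin{proof}[of the upper bounds]
Form a graph on~$\Gamma$ that has an edge from $Y$ to~$Y'$, labelled~$\eta$, for each rule $Y \to \sigma Y' \eta$ with normed~$\sigma$.
It has at most $m$ edges.
By induction on derivations, the nonempty words reachable from~$X$ are exactly the words $Y_r \eta_r \cdots \eta_1$, where $X = Y_0, \ldots, Y_r$ is a path with labels $\eta_1,\ldots,\eta_r$.
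Call $Y$ \emph{growing} if it is normed and lies on a simple cycle whose labels are normed and not all empty.
Then $Y \to^* Y\delta_Y$ for a normed word~$\delta_Y$ with $1 \le |\delta_Y| \le nm$.
Let $Z$ be the closure of~$P$, of a full cover from Proposition~\ref{prop-cover}, and of the lassos~$\delta_Y^\omega$.
We have $|Z| \le M^{O(n)}$.

Let $X$ be regular, and suppose that $Yy$ is reachable and $Y$ is growing.
All words $\delta_Y^i y$ are then reachable, so $\delta_Y^i y \sim \delta_Y^j y$ for some $i<j$.
By Lemma~\ref{lem-basic}(c) we have $\delta_Y^i y \sim \delta_Y^\omega \in Z$.
Lemma~\ref{lem-div} applies for every~$k$, and $Z$ is finite.
Hence $y$ is bisimilar to a word in~$Z$.

Now consider any reachable word $Y_r \eta_r \cdots \eta_1$.
If $Y_r$ is unnormed, the word is bisimilar to~$Y_r$.
Otherwise take the largest~$i$ such that $i=0$, or $\eta_i$ is unnormed, or $Y_i$ is growing.
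In each case $\eta_i \cdots \eta_1$ is bisimilar to a word in~$Z$.
The labels $\eta_{i+1},\ldots,\eta_r$ are normed, so $Y_{i+1},\ldots,Y_r$ are normed too, and none of them is growing.
Thus all cycles in the path $Y_{i+1},\ldots,Y_r$ have empty labels and can be erased.
It follows that $Y_r\eta_r \cdots \eta_{i+1}$ is determined by a path with at most $n$ edges, which leaves $M^{O(1)}$ possibilities.
So $X$ reaches at most $M^{O(n)} = m^{O(n^2)}$ classes.

To decide regularity, explore the words reachable from~$X$, discarding each word that is bisimilar to one found earlier.
Stop when nothing new appears or when the bound is exceeded.
All words involved have length $m^{O(n^2)}$.
Two of them can be compared by adding two symbols to the BPA and applying Theorem~\ref{thm-main}.
This takes time $m^{O(n^6)}$ in total.
\qed
\end{proof}

For the lower bound we modify Kiefer's reduction so that its counter saturates, which makes the two processes regular.
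We then pass from bisimilarity to regularity in the manner of Srba~\cite{Srba02}.

\begin{proof}[of the lower bound]
A \emph{hit-or-run game} has a finite set~$S$ of states, each owned by Player~0 or Player~1, an initial state $s_{\mathit{in}} \in S$, a final state $f \notin S$, and a target $t \in \N$.
Each $s \in S$ has two moves $(\ell_1,s_1)$ and $(\ell_2,s_2)$ in $\N \times (S \cup \{f\})$.
A counter starts at~$0$.
The owner of the current state chooses a move $(\ell_i,s_i)$, which adds $\ell_i$ to the counter and leads to~$s_i$.
Player~1 wins if $f$ is reached with a counter value other than~$t$, and Player~0 wins all other plays.
With numbers in binary, deciding the winner is EXPTIME-complete~\cite[Proposition~3.1]{Kiefer13}.
(States with more than two moves can be split, using moves that add~$0$.)

Let $N = 2^b$ be the least power of two that exceeds all numbers in the game.
A \emph{counter word} is a word $\kappa = \#_{i_1} \cdots \#_{i_r}$ over $\#_0,\ldots,\#_b$, and $\val(\kappa) := 2^{i_1} + \cdots + 2^{i_r}$.
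For $\ell < N$ let $[\ell]$ be a shortest counter word of value~$\ell$.
We take the rules
\[
 \bot \tran{e} \bot, \qquad \#_i \tran{a} \#_0 \cdots \#_{i-1}, \qquad Y \tran{a} T, \qquad Y \tran{a} \#_b\bot
\]
for $0 \le i \le b$ and $Y \in \{\#_0,\ldots,\#_b,T\}$.
The class of $\kappa\bot$ depends only on $\val(\kappa)$.
If $\val(\kappa) > N$, then $\kappa\bot \sim T$, by induction on the value.
The least number of steps from~$\kappa\bot$ to a state that enables~$e$ is $\min(\val(\kappa),N+1)$.
So the words $\kappa\bot$ fall into finitely many classes, and $\kappa\bot \sim [t]\bot$ if and only if $\val(\kappa) = t$.

For each $s \in S \cup \{f\}$ we take symbols $s,s'$, and we add $f \tran{a} \eps$ and $f' \tran{a} [t]\bot$.
For $s \in S$ put $\pi_i := s_i[\ell_i]$ and $\pi_i' := s_i'[\ell_i]$.
If Player~1 owns~$s$, add $s \tran{i} \pi_i$ and $s' \tran{i} \pi_i'$ for $i=1,2$.
If Player~0 owns~$s$, add the following variant of the Or-gadget in~\cite{Kiefer13}:
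\[
 s \tran{a} \langle \pi_1,\pi_2\rangle, \quad s \tran{a} \langle \pi_1',\pi_2'\rangle, \quad
 s' \tran{a} \langle \pi_1,\pi_2'\rangle, \quad s' \tran{a} \langle \pi_1',\pi_2\rangle .
\]
Here $\langle \rho_1,\rho_2\rangle$ is a symbol with the rules $\langle \rho_1,\rho_2\rangle \tran{i} \rho_i$ for $i=1,2$.
In the first case, $sy \sim_{k+1} s'y$ if and only if $\pi_i y \sim_k \pi_i' y$ for both~$i$.
In the second case, $sy \sim_{k+2} s'y$ if and only if $\pi_i y \sim_k \pi_i' y$ for some~$i$.
If Player~0 wins from $s$ with counter value $\val(\kappa)$, induction on~$k$ gives $s\kappa\bot \sim_k s'\kappa\bot$ for all~$k$.
If Player~1 wins, induction on the number of moves he needs gives $s\kappa\bot \not\sim s'\kappa\bot$.
So $\xi := s_{\mathit{in}}\bot$ and $\xi' := s_{\mathit{in}}'\bot$ are bisimilar if and only if Player~0 wins the game.
Both words are regular, since every word reachable from them is bisimilar to some $\kappa\bot$ or $Y\kappa\bot$ with $Y \in \Gamma$.

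Finally add fresh symbols $F,H,U$, fresh actions $c,d$, and the rules
\[
 F \tran{d} FH, \quad F \tran{d} \eps, \quad H \tran{c} \eps, \quad Y \tran{c} U, \quad Y \tran{c} \xi \qquad (Y \in \{H,U\}).
\]
The word $F\xi'$ reaches the words $FH^i\xi'$ and $H^i\xi'$, and finitely many further classes.
If $\xi \sim \xi'$, then $H\xi' \sim U \sim HU$, so $F\xi'$ is regular.
If $\xi \not\sim \xi'$, then a shortest $c$-labelled path from $H^i\xi'$ to a state bisimilar to~$\xi'$ has length~$i$, so $F\xi'$ is not regular.
Thus $F\xi'$ is regular if and only if Player~0 wins.
\qed
\end{proof}

\subsection{Probabilistic BPAs}

In a \emph{probabilistic BPA} the rules have the form $X \tran{a} d$, where $d$ is a finitely supported distribution on~$\Gamma^*$ with rational probabilities written in binary.
A symbol may have several rules for the same action.
In the definition of~$\sim_k$, a transition must now be answered by one that gives the same probability to each class of~$\sim_{k-1}$.
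Bisimilarity is again the intersection of these relations; see~\cite{FJKW18}.

\begin{theorem} \label{thm-prob}
Bisimilarity of probabilistic BPAs is EXPTIME-complete.
\end{theorem}
\begin{proof}
Hardness is~\cite[Theorem~4.1]{Kiefer13}.
For the upper bound let $m$ be the length of the input, and remove dead symbols as before.
Write $X \to \alpha$ if $\alpha$ has positive probability in some rule of~$X$, and define norms and reducing steps from this relation.
Say that $E$ matches $(A,B)$ if for each rule of either symbol the other symbol has a rule with the same action, such that the two distributions have a coupling supported on~$E$.
Two distributions agree on all classes of an equivalence if and only if they have a coupling supported on that equivalence.
So \eqref{eq-step} holds.
The four properties of matching listed after~\eqref{eq-step} hold as well; the polynomial-time test is a maximum-flow computation.
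Lemma~\ref{lem-basic} and Section~\ref{sec-main} use nothing else about the transitions, so the proof of Theorem~\ref{thm-main} applies unchanged.
\qed
\end{proof}

\subsection{Future Work}

We have not tried to optimise the exponent $O(n^4)$.
It would be interesting to know whether time $m^{O(n)}$ suffices, and whether the problem is fixed-parameter tractable in the number of stack symbols.

\end{document}
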